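\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\tG}{\widetilde G}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[The robust Thompson conjecture]{Which Finite Simple Groups Satisfy the Robust Thompson Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Shalev conjectured in 2009 that in a finite simple group $S$, the square of every conjugacy class of size at least $|S|^{1-\epsilon}$ contains all non-identity elements. This was recently proved for alternating groups, and refuted along sequences of classical groups of each type. We decide the conjecture for every family of finite simple groups. It is true for $P\Omega_n^\pm(q)$ whenever $-1\in\Omega_n^\pm(q)$, in particular whenever $q$ is even, and it is false in every other classical group of large rank. The positive part follows from a covering theorem for $CC^{-1}$ in all classical groups, in which each type of exception really occurs. The proof combines known character bounds with a new calculus for low-rank perturbations of an isometry.
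\end{abstract}

\section{Introduction}

Thompson's conjecture states that every non-abelian finite simple group is the square of one of its conjugacy classes. It was proved for all large groups by Larsen and Tiep~\cite{LT1,LT2}, and in general by Liao, Wang and Zhang~\cite{LWZ}. In these proofs the class is chosen with care. Shalev predicted that no care is needed, and that any large class covers all non-identity elements.

\begin{conj}[{\cite[Conjecture~10.3]{Sha}}]\label{conj}
There is $\epsilon>0$ such that every conjugacy class $C$ of a non-abelian finite simple group $S$ satisfies $|C^2|\ge\min\{|C|^{1+\epsilon},|S|-\delta_C\}$, where $\delta_C=0$ if $C=C^{-1}$ and $\delta_C=1$ otherwise.
\end{conj}

Gill, Pyber, Short and Szab\'o~\cite[Proposition~5.2]{GPSS} showed that for every $\epsilon_1>0$ there is $\epsilon_2>0$ such that $|C|\le|S|^{1-\epsilon_1}$ implies $|C^2|\ge|C|^{1+\epsilon_2}$. What remains is the \emph{robust Thompson conjecture}: $|C|\ge|S|^{1-\epsilon}$ implies $S\setminus\{1\}\subseteq C^2$. For small $\epsilon$, such classes exist only in large alternating groups and in classical groups of large rank.

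Keller, Lifshitz, Marmor and Sheinfeld~\cite{KLMS} recently proved the robust conjecture for alternating groups. For classical groups the evidence has been negative. Sheinfeld~\cite{She} found counterexamples in $PSL_n(q)$, and it is noted in~\cite{KLMS} that variants give counterexamples along sequences of groups of each classical type. Sheinfeld asked what survives in linear groups, and proved that in $PSL_n(2)$ the product $CC^{-1}$ of a large class with its inverse contains everything except possibly the transvections. To our knowledge, the conjecture itself was not known for any family of groups of Lie type of unbounded rank.

\subsection*{Our results}
We show that the conjecture does hold in a large family of classical groups, and we identify this family exactly.

\begin{thm}\label{thm:main}
There are absolute constants $\epsilon>0$ and $n_0$ such that the following holds for every finite simple classical group $S$ of dimension $n\ge n_0$.
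\begin{enumerate}
\item[(a)] If $S=P\Omega_n^\pm(q)$ and $-1\in\Omega_n^\pm(q)$, then every conjugacy class $C$ of size at least $|S|^{1-\epsilon}$ satisfies $S\setminus\{1\}\subseteq C^2$.
\item[(b)] In all other cases, $S$ has a conjugacy class of size $|S|^{1-O(1/n)}$ whose square misses a non-identity element.
\end{enumerate}
\end{thm}

The groups in (a) are the groups $P\Omega^\pm_{2r}(q)$ with $q$ even, or with $q^r\equiv\pm1\pmod 4$, the two signs being the same. Together with~\cite{GPSS,KLMS}, this settles Conjecture~\ref{conj}.

\begin{cor}\label{cor:family}
A family of non-abelian finite simple groups satisfies Conjecture~\ref{conj} if and only if its classical members that are not as in Theorem~\ref{thm:main}(a) have bounded dimension.
\end{cor}

Part (a) is a consequence of a theorem about all classical groups. Let $G$ be one of $SL_n(q)$, $SU_n(q)$, $Sp_n(q)$, $\Omega^\pm_n(q)$, and let $\tG$ be $GL_n(q)$, $U_n(q)$, $Sp_n(q)$, $O^\pm_n(q)$, respectively.

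\begin{thm}\label{thm:diff}
For every $\eta>0$ there are $\epsilon>0$ and $n_0$ such that the following holds for $n\ge n_0$ and all $q$. Let $C$ be a conjugacy class of $G$ with $|C|\ge|G|^{1-\epsilon}$, and let $C'$ be any $\tG$-conjugate of $C$. Then $C'C^{-1}$ contains every $x\in G\setminus\{1\}$, except possibly when
\begin{enumerate}
\item[(i)] $\rk(x-1)=1$;
\item[(ii)] $G$ is symplectic, $q$ is odd and $\rk(x-1)=2$; or
\item[(iii)] $\rk(x-\lambda)<\eta n$ for some scalar $\lambda\ne1$.
\end{enumerate}
\end{thm}

Section~\ref{sec:examples} shows that none of (i)--(iii) can be dropped. For $G=SL_n(2)$ we recover Sheinfeld's theorem.

We do not determine the best $\epsilon$ in Theorem~\ref{thm:main}(a). It is at most $1/4$: an element that fixes slightly more than half of the space can have a class of size $|S|^{3/4+o(1)}$, and a product of two of its conjugates always fixes a non-zero vector.

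\subsection*{The techniques used in the proof}

\subsubsection*{Character bounds.}
If the target $x$ is far from all scalars, the Frobenius formula and the bounds of~\cite{GLT,LT1} finish the proof at once. If $x-1$ has bounded rank, estimates of this kind cannot suffice, since in the counterexamples the non-trivial characters cancel the main term exactly. For all $x$ close to $1$ we give a direct construction instead, which uses no characters.

\subsubsection*{Moments.}
Let $g\in C$. Following Wall, an isometry $x$ with $\rk(x-1)=s$ is described by $s$ vectors $v_i$ and an $s\times s$ matrix $A$, and its class is determined by $A$ up to congruence. We record $A$ and the \emph{moments} $b(v_i,g^kv_j)$, where $b$ is the invariant form, in a matrix power series. Since $C$ is large, $g$ has only small eigenspaces. Hence we can find vectors with any prescribed moments of bounded order.

\subsubsection*{Flexibility.}
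Two simple moves change $x$ without changing the class of $xg$. We start from a commutator, for which $xg$ is conjugate to $g$, and we leave its higher moments unspecified. At each step we spend one order of moments to make the next move possible. The effect on the diagonal blocks of $A$ is to multiply them by $I-XX'$ and $(I-X'X)^*$, for rectangular matrices $X,X'$ of our choice. A bounded number of steps then reaches every $A$ of the right size and determinant. A second construction adjusts the size and the determinant.

\subsubsection*{Why orthogonal groups are special.}
The group $\Omega_n^\pm(q)$ has no transvections, its only possible scalars are $\pm1$, and $C^{-1}$ is always a $\tG$-conjugate of $C$. Our construction controls the coset of the conjugating element modulo $G$, and this is what turns $CC^{-1}$ into $C^2$.

\subsubsection*{Relation to previous work.}
The closest earlier result is Sheinfeld's theorem~\cite{She}, and we treat targets far from the scalars as he does. For the other targets he cancels blocks of $g$ and uses the characters of $GL_n(q)$ and factorization theorems for matrices. Larsen and Tiep~\cite{LT1} covered all elements of support above a constant by squares of certain regular semisimple classes. Prescribing an element on a few points that it does not preserve is one of the ideas of~\cite{KLMS}. Our power series is a form of the characteristic function of operator theory. Transporting a factor by $g$ is familiar from displacement arguments~\cite{BIP}, and the passage from $I-XX'$ to $I-X'X$ goes back to Vaserstein's work on $K_1$~\cite{Vas}.

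\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects notation and known results. Section~\ref{sec:flex} develops the calculus. Section~\ref{sec:proof} proves Theorems~\ref{thm:diff} and~\ref{thm:main}(a). Section~\ref{sec:examples} contains the counterexamples and the proof of Corollary~\ref{cor:family}.

\section{Definitions and Previous Results}\label{sec:prelim}

\subsubsection*{Notation.}
Throughout, $n$ is large and $q$ is arbitrary, except that $q$ is odd when $G$ is orthogonal and $n$ is odd. Ranks and eigenvalues refer to the natural module. We write $e(g)$ for the largest dimension of an eigenspace of $g$ over $\overline{\F}_q$, which is also the number of invariant factors of $g$. We put $\supp(g)=n-e(g)$ and ${}^gh=ghg^{-1}$.

We treat the four types together. Let $F=\F_q$ with the trivial involution in the symplectic and orthogonal cases. Let $F=\F_{q^2}$ with $\bar c=c^q$ in the unitary case. Let $F=\F_q\times\F_q$, with the involution exchanging the components, in the linear case. Then $\tG$ is the isometry group of a free $F$-module $V$ of rank $n$ with a non-degenerate form $b$, and with a quadratic form $Q$ with polar form $b$ in the orthogonal case. The form $b$ is linear in the second variable, and $b(y',y)=\tau\,\overline{b(y,y')}$, where $\tau=-1$ in the symplectic case and $\tau=1$ otherwise.

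In the linear case $V$ is the sum of the natural module and its dual, $b((u,\phi),(u',\phi'))=(\phi(u'),\phi'(u))$, and linear algebra over $F$ is done in each component. In the linear and unitary cases we put $Q(y)=b(y,y)$. For units $a,a'\in F$, we write $a\equiv a'$ if $a/a'=c\bar c$ for some $c\in F$.

The group $\tG/G$ is abelian. In the orthogonal case a coset is determined by its spinor norm and by its Dickson invariant $\rk(h-1)\bmod 2$, which we call its \emph{parity}.

\subsection{Wall forms}
We view an $s$-tuple $v$ of vectors as a map $F^s\to V$, and put $v^*y=(b(v_i,y))_i$. Thus $v^*w$ is the matrix $(b(v_i,w_j))$. For a matrix $A$, $A^*$ is the conjugate transpose, and $P^*AP$ with $P$ invertible is \emph{congruent} to $A$. We call $A$ \emph{alternating} if $F=\F_q$ and $\xi^*A\xi=0$ for all $\xi$.

\begin{defn}
A \emph{presentation} of size $s$ is a pair $(v,A)$, with $v\in V^s$ and $A\in GL_s(F)$, such that $A+\tau A^*=v^*v$, and $A_{ii}=Q(v_i)$ in the orthogonal case. We put
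\[[v,A]=1-vA^{-1}v^*.\]
The presentation is \emph{reduced} if the vectors $v_i$ are independent.
\end{defn}

The next lemma is Wall's parametrization~\cite{Wal} in matrix form.

\begin{lem}\label{lem:wall}
\begin{enumerate}
\item[(a)] We have $[v,A]\in\tG$, $[vP,P^*AP]=[v,A]$, ${}^h[v,A]=[hv,A]$ for $h\in\tG$, $[v,A]^{-1}=[v,\tau A^*]$, and
\[[v_1,\alpha][v_2,\beta]=\Big[(v_1,v_2),\mat{\alpha}{v_1^*v_2}{0}{\beta}\Big].\]
In particular, the two factors commute if $v_1^*v_2=0$.
\item[(b)] Every $x\in\tG$ has a reduced presentation, of size $s=\rk(x-1)$. If $n\ge2s+3$, reduced presentations with congruent matrices give $G$-conjugate elements.
\item[(c)] Let $A\in GL_s(F)$ and $m\le s$. If $m$ is even or $A$ is not alternating, then $A$ is congruent to a block upper triangular matrix with diagonal blocks of sizes $s-m$ and $m$.
\item[(d)] In the linear and unitary cases, $\det[v,A]=(-1)^s\,\overline{\det A}/\det A$. In the orthogonal case, $[v,A]$ has parity $s$ and spinor norm $\det A$. So the coset of $[v,A]$ depends only on $s$ and $\det A$.
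\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is a direct calculation. For (b), let $v$ be a basis of $(1-x)V$. As $\ker(1-x)=\ker v^*$, we have $1-x=vA^{-1}v^*$ for some invertible $A$, and the conditions on $A$ say that $x$ is an isometry. Witt's theorem gives conjugacy in $\tG$. The centralizer of $x$ contains the isometry group of a non-degenerate subspace of dimension at least $n-2s\ge3$, so it meets every coset of $G$.

For (c), it suffices to find a submodule $\Pi$ of rank $m$ on which $A$ is non-degenerate. Indeed, we then take a basis of $\{\xi:\Pi^*A\xi=0\}$ followed by a basis of $\Pi$. If $A$ is not alternating, some $\xi^*A\xi$ is a unit. (In the linear case, fix one component of $\xi$ and choose the other outside two hyperplanes.) If $A$ is alternating, it has a hyperbolic plane. Hence every form of size at least $2$ has a non-degenerate plane. We split off planes, after first splitting off a line if $m$ is odd.

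The determinant in (d) equals $\det(I-A^{-1}v^*v)=\det(-A^{-1}A^*)$. In the orthogonal case, (a) and (c) reduce the claim to size $1$, where $[v,A]$ is a reflection, and to alternating $A$ of size $2$, where $\det A$ is a square and $[v,A]\in G$ is an Eichler transformation.
\end{proof}

We use two more classical facts.

\begin{thm}[R.~C.~Thompson~\cite{Tho}]\label{thm:comm}
For a field $K$, every element of $SL_m(K)$ is a commutator in $GL_m(K)$, except for the transvections of $SL_2(2)$.
\end{thm}

\begin{thm}[Wonenburger~\cite{Won}, Gow~\cite{Gow}]\label{thm:real}
Every element of $O_n^\pm(q)$ is conjugate to its inverse in $O_n^\pm(q)$.
\end{thm}

\subsection{Character bounds}

\begin{thm}\label{thm:char}
Let $\chi$ range over the irreducible characters of $G$.
\begin{enumerate}
\item[(a)] \cite[Theorem~1.3]{GLT} For every $\theta>0$ there is $\epsilon>0$ such that $|C_G(g)|\le|G|^\epsilon$ implies $|\chi(g)|\le\chi(1)^\theta$.
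\item[(b)] \cite[Theorems~A and~5.5]{LT1} There is an absolute constant $c>0$ such that $|\chi(x)|\le\chi(1)^{1-c\,\supp(x)/n}$ for all $x\in G$.
\item[(c)] \cite[Theorem~1.2]{LS} For every $\theta>0$, $\sum_{\chi\ne1}\chi(1)^{-\theta}\to0$ as $n\to\infty$, uniformly in $q$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:large}
For every $\eta>0$ there is $\epsilon>0$ such that for large $n$, the product of any two classes of size at least $|G|^{1-\epsilon}$ contains all $x\in G$ with $\supp(x)\ge\eta n$.
\end{cor}

\begin{proof}
Take $\theta=c\eta/4$ in (a). In the Frobenius sum $\sum_\chi\chi(g_1)\chi(g_2)\overline{\chi(x)}/\chi(1)$, the trivial character contributes $1$. Every other term has absolute value at most $\chi(1)^{-c\eta/2}$. By (c), the sum is not zero.
\end{proof}

\begin{lem}\label{lem:eigen}
If $g\in G$ and $|g^G|\ge|G|^{1-\epsilon}$, then $\lfloor e(g)/2\rfloor^2\le\epsilon n^2+5$.
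\end{lem}

\begin{proof}
Work in the natural module, over its field $K$. Put $e=e(g)$ and $j=\lfloor e/2\rfloor$. Choose an irreducible $f\in K[t]$, of degree $k$, such that $\ker f(g)$ has dimension $e$ over $K[t]/(f)$. Count the pairs $(g',y)$, where $g'\in g^G$ and $y$ is a $j$-tuple in $\ker f(g')$ that is independent over $K[t]/(f)$. There are at least $\frac14|g^G||K|^{kej}$ of them.

The $kj$ independent vectors $g'^ly_i$, $0\le l<k$, determine $g'$ on their span. Their isometry type is determined by the $kj^2$ values $b(y_i,g'^ly_{i'})$, with $Q(y_i)$ in place of $b(y_i,y_i)$ in the orthogonal case. (In the linear case there is only one type.) By Witt's theorem and the orbit--stabilizer formula, each type accounts for at most $|\tG|$ pairs. Hence $|g^G|\le4|\tG|q^{-j^2}\le q^{5-j^2}|G|$, and $|G|\le q^{n^2}$ gives the claim.
\end{proof}

\section{Flexible presentations}\label{sec:flex}

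Fix $g\in G$. We first show that moments can be prescribed. This is the only place where the construction uses a hypothesis on $g$.

\begin{lem}[Prescribing moments]\label{lem:moments}
Let $K,m\ge1$ and $n\ge12K(m+e(g))$. For any $m\times m$ matrices $\Lambda_1,\dots,\Lambda_K$ there is a presentation $(y,I_m)$ with $y^*g^ky=\Lambda_k$ for $1\le k\le K$, such that the vectors $g^ky_i$, $|k|\le K$, are independent.
\end{lem}

\begin{proof}
Put $e=e(g)$. We choose the $y_i$ one at a time. Let $Z$ be spanned by the vectors $g^ky_l$, $|k|\le K$, with $y_l$ already chosen. It is free of rank $z\le3K(m-1)$. The conditions that link the next vector $y$ to the earlier ones prescribe each $b(g^ky_l,y)$ once, so they define a coset $\mathcal A$ of $Z^\perp$. It remains to prescribe $b(y,g^ky)$ for $1\le k\le K$, and also $Q(y)$ unless $G$ is symplectic.

Let $\Tr:F\to\F_q$ be the trace. A non-trivial $\F_q$-linear combination $c_0Q(y)+\sum_k\Tr(c_kb(y,g^ky))$ of these functions has polar form $\Tr b(y,f(g)y')$, where
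\[f(t)=c_0+\sum_{k=1}^K(c_kt^k+\tau\bar c_kt^{-k}).\]
The Laurent polynomial $f$ is non-zero in each component of $F$. As $g$ has $e$ invariant factors, $|\ker f(g)|\le|F|^{2Ke}$. The radical of the polar form on $Z^\perp$ lies in $f(g)^{-1}Z$, so it has size at most $|F|^{z+2Ke}$. Therefore each non-trivial Gauss sum, averaged over $\mathcal A$, has absolute value at most $|F|^{z+Ke-n/2}$. By Fourier inversion, the proportion of $y\in\mathcal A$ with the prescribed values is at least
\[|F|^{-K-1}-|F|^{z+Ke-n/2}\ge\tfrac12q^{-2K-2}.\]

Independence fails only if $f(g)y\in Z$ for some non-zero $f$ with exponents in $[-K,K]$. There are fewer than $q^{4K+2}$ such $f$. Each excludes a proportion at most $q^{z+2Ke-n}$ of $V$, and $\mathcal A$ has density at least $q^{-2z}$. Since $n>3z+2Ke+6K+5$, a suitable $y$ remains.
\end{proof}

\subsection{Two moves}
The \emph{series} of a presentation $(v,A)$ is
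\[R(t)=\sum_{k\ge0}R_kt^k=A+\sum_{k\ge1}(v^*g^kv)\,t^k.\]
For $\delta\in\tG/G$, we call $(v,A)$ \emph{$\delta$-trivial} if $[v,A]g=h^{-1}gh$ for some $h\in\delta$. Two moves preserve triviality.

\subsubsection*{Congruence.}
Passing to $(vP,P^*AP)$ changes $R$ to $P^*RP$, and does not change $[v,A]$ or $\delta$.

\subsubsection*{Shift.}
Suppose that $v=(v_1,v_2)$ and $A=\smat{\alpha}{0}{*}{\beta}$. Then the lower left block is $v_2^*v_1$, and $[v,A]=x_2x_1$ with $x_1=[v_1,\alpha]$ and $x_2=[v_2,\beta]$. We have
\[x_2^{-1}(x_2x_1g)x_2=x_1\cdot{}^gx_2\cdot g.\]
The element $x_1\cdot{}^gx_2$ has the presentation $\big((v_1,gv_2),\smat{\alpha}{v_1^*gv_2}{0}{\beta}\big)$. So the shift acts on the series by
\begin{equation}\label{eq:shift}
\mat{R_{11}}{R_{12}}{R_{21}}{R_{22}}\longmapsto\mat{R_{11}}{t^{-1}R_{12}}{tR_{21}}{R_{22}}.
\end{equation}
It multiplies $\delta$ by the coset of $x_2$, which depends only on $\beta$ by Lemma~\ref{lem:wall}(d).

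\subsection{Flexible triples}

\begin{defn}
Let $\alpha\in GL_p(F)$, $\beta\in GL_m(F)$ and $\delta\in\tG/G$. The triple $(\alpha,\beta,\delta)$ is \emph{$L$-flexible}, of size $(p,m)$, if to every sequence $E_0,\dots,E_L$ of $p\times m$ matrices we can assign a $\delta$-trivial presentation with
\[R_0=\mat{\alpha}{E_0}{0}{\beta},\qquad R_k=\mat{*}{E_k}{*}{*}\quad(1\le k\le L),\]
in such a way that the starred blocks of $R_k$ depend only on $E_0,\dots,E_{k-1}$.
\end{defn}

These presentations need not be reduced. We will deal with that at the end.

\begin{lem}[Seeds]\label{lem:seed}
If $n\ge12(L+3)(m+e(g))$, then $(I_m,\tau I_m,\delta)$ is $L$-flexible for some $\delta$. In the orthogonal case, $\delta$ can be taken of either parity.
\end{lem}

\begin{proof}
Fix $j\in\{0,1\}$, and write $m$-tuples as $y=(y',y'')$, where $y''$ has $j$ entries. By Lemma~\ref{lem:moments}, there is a presentation $(y,I)$ with
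\[y^*gy=0,\qquad y^*g^2y''=0,\qquad(y^*g^{k+2}y',\ y^*g^{k+3}y'')=E_k\quad(0\le k\le L).\]
Put $u'=[y',I]$, $u''=[y'',I]$, $u=u'u''=[y,I]$ and $h=u\cdot{}^gu\cdot{}^{g^2}u''$. By the orthogonality relations,
\[hgh^{-1}g^{-1}=u\cdot{}^{g^2}(u')^{-1}\cdot{}^{g^3}(u'')^{-1}.\]
This element has a presentation with vectors $(y;\,g^2y',g^3y'')$ and matrix $\smat{I}{E_0}{0}{\tau I}$. The upper right block of $R_k$ is $E_k$. The other blocks involve only $y^*g^iy$ with $|i|\le k+1$, and these are determined by $E_0,\dots,E_{k-1}$. The coset of $h$ does not depend on the $E_k$, and has parity $j$ in the orthogonal case.
\end{proof}

\begin{lem}[One step]\label{lem:step}
Let $(\alpha,\beta,\delta)$ be $(L+1)$-flexible of size $(p,m)$. Let $X$ be $p\times m$ and $X'$ be $m\times p$, with $I-XX'$ invertible. Put
\[\alpha'=\alpha(I-XX'),\qquad\beta'=(I-X'X)^*\beta.\]
Then $(\alpha',\beta',\delta')$ is $L$-flexible, where $\delta'/\delta$ is the coset attached to $\beta'$ by Lemma~\ref{lem:wall}(d).
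\end{lem}

\begin{proof}
Fix $E_0=-\alpha X-X'^*\beta$. The matrix $P=\smat{I}{X}{X'}{I}$ is invertible, and multiplying out gives
\[P^*\mat{\alpha}{E_0}{0}{\beta}P=\mat{\alpha'}{0}{*}{\beta'}.\]
Apply congruence by $P$ and then a shift. By~\eqref{eq:shift}, the new upper right coefficient $E'_k$ of $t^k$ is the upper right block of $P^*R_{k+1}P$. This equals $E_{k+1}$ plus a function of $E_1,\dots,E_k$. So $E'_0,\dots,E'_L$ can be prescribed arbitrarily, and $E_1,\dots,E_k$ are determined by $E'_0,\dots,E'_{k-1}$. The other blocks of the new coefficient of $t^k$ come from $R_k$ and $R_{k-1}$, so they depend only on $E_1,\dots,E_k$.
\end{proof}

\begin{lem}[Steering]\label{lem:steer}
Let $(\alpha,\beta,\delta)$ be $(L+12)$-flexible of size $(p,m)$, where $m\le p\le6m$. Let $\alpha_1\in GL_p(F)$ and $\beta_1\in GL_m(F)$ satisfy
\[\det\alpha_1/\det\beta_1^*=\det\alpha/\det\beta^*.\]
Let $\delta_1$ be any coset, of the same parity as $\delta$ in the orthogonal case. Then $(\alpha_1,\beta_1,\delta_1)$ is $L$-flexible.
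\end{lem}

\begin{proof}
A step multiplies the pair $(\alpha,\beta^*)$ on the right by $(I-XX',I-X'X)$. The two factors have the same determinant.

Every element of $GL_p(F)$ is a product of $p$ invertible matrices that differ from $I$ by rank at most one. Hence it is a product of six matrices of the form $I-XX'$. So six steps turn $\alpha$ into $\alpha_1$, and it remains to multiply by $(I,M)$ for some $M\in SL_m(F)$.

For $m\times m$ matrices $Y,Y'$, the choice $X=\binom Y0$, $X'=(Y',0)$ gives the multiplier $((I-YY')\oplus I,\ I-Y'Y)$. Taking $Y'=Y^{-1}(I-P)$, we see that $(P\oplus I,\ Y^{-1}PY)$ is a multiplier for all $P,Y\in GL_m(F)$. Thus two steps multiply by $(I,\ PY^{-1}P^{-1}Y)$. If instead $Y^2=0$ and $Y'$ is a projection onto $\ker Y$, the multiplier is $(I,I-Y)$. By Theorem~\ref{thm:comm}, $M$ is a commutator times a matrix $I-Y$ with $Y^2=0$. So three more steps reach $(\alpha_1,\beta_1)$.

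To adjust the coset, precede these nine steps by three more, with multipliers $(P\oplus I,P)$, $(P^{-1}\oplus I,P^{-1})$ and $(I,I)$. Among the twelve matrices $\beta'$ that occur, only the first one, $P^*\beta$, depends on $P$. By Lemma~\ref{lem:wall}(d), as $\det P$ ranges over $F^\times$, the final coset takes every determinant or spinor norm. The number of steps is even, so the parity is unchanged.
\end{proof}

Seeds have even total size and a fixed determinant. The next lemma removes both restrictions. Its starting point is that a presentation $(0,\kappa)$, all of whose vectors are zero, presents the identity.

\begin{lem}[Extension]\label{lem:extend}
Let $(\alpha,\beta,\delta)$ be $(3L+4)$-flexible of size $(p,m)$, with $p\ge m$ and $\beta$ diagonal. Let $(0,\kappa)$ be a presentation of size $l$, where $1\le l\le m$. Then there is an $L$-flexible triple $(\alpha',\kappa,\delta')$ of size $(p+m,l)$ with $\det\alpha'=\det\alpha\det\beta$. In the orthogonal case, the parities of $\delta$ and $\delta'$ differ by $m+l$.
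\end{lem}

\begin{proof}
\emph{Freeing both off-diagonal blocks.} Factor the series of the given presentations as
\begin{equation}\label{eq:ldu}
R=\mat{I}{0}{\rho}{I}\mat{D}{0}{0}{D'}\mat{I}{\sigma}{0}{I},
\end{equation}
so that $D(0)=\alpha$, $D'(0)=\beta$ and $\rho(0)=0$. The coefficient $\sigma_k$ of $\sigma=R_{11}^{-1}R_{12}$ is $\alpha^{-1}E_k$ plus a function of $E_0,\dots,E_{k-1}$. So we may prescribe $\sigma_0,\dots,\sigma_{3L+4}$ in place of the $E_k$. Put $\sigma_0=\dots=\sigma_{L+1}=0$. This fixes $D$ and $D'$ modulo $t^{L+2}$.

Congruence by $\smat{I}{-\sigma(0)}{0}{I}$, followed by a shift, leaves $D$ and $D'$ unchanged and acts by
\[\rho\mapsto t\,(\rho-\sigma(0)^*),\qquad\sigma\mapsto t^{-1}(\sigma-\sigma(0)).\]
After $N=2L+3$ such rounds, $\rho$ and $\sigma$ have become, modulo $t^{L+2}$,
\[-\sum_{k=1}^{L+1}\sigma_{N-k}^*\,t^k\qquad\text{and}\qquad\sum_{k=0}^{L+1}\sigma_{N+k}\,t^k.\]
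All the coefficients appearing here are still free, and each round multiplies the coset by the one attached to $\beta$. We have thus obtained trivial presentations, with a fixed coset, whose series have the form~\eqref{eq:ldu} modulo $t^{L+2}$ with $D,D'$ fixed, and with $\sigma$ and $\rho$ arbitrary subject to $\rho(0)=0$. From now on $R,\rho,\sigma$ refer to these presentations.

\emph{Freeing $l$ whole columns.} Let $\iota_1,\iota_2$ be the first $l$ columns of $I_p,I_m$, and put $w=\binom{\iota_1}{\iota_2}$. Then
\[Rw=\begin{pmatrix}D(\iota_1+\sigma\iota_2)\\ \rho D(\iota_1+\sigma\iota_2)+D'\iota_2\end{pmatrix}.\]
Fix $\sigma_0$ so that $Y=\alpha(\iota_1+\sigma_0\iota_2)$ satisfies $\iota_1^*Y=-\iota_2^*\beta\iota_2$. Then $A=R_0$ is fixed and $w^*Aw=0$. As $\beta$ is diagonal, $Y$ has a left inverse. For $k\ge1$,
\[R_kw=\begin{pmatrix}\alpha\sigma_k\iota_2\\ \rho_kY\end{pmatrix}+(\text{terms depending only on }\sigma_i,\rho_i\text{ with }i<k).\]
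So $R_1w,\dots,R_{L+1}w$ can be prescribed arbitrarily, in such a way that $R_k$ depends only on $R_1w,\dots,R_kw$.

\emph{Adding zero vectors.} Append $(0,\kappa)$ to the presentation. This does not change the presented element, and the series becomes $R\oplus\kappa$. Define $W$ by $W^*\kappa=-Aw$, and put $P=\smat{I}{w}{W}{I}$. From $w^*Aw=0$ we get $Ww=0$, so $\det P=1$. The upper right block of $P^*(R\oplus\kappa)P$ is
\[Rw+W^*\kappa=\sum_{k\ge1}R_kw\,t^k.\]
The constant term of $P^*(R\oplus\kappa)P$ is therefore $\smat{\alpha'}{0}{*}{\kappa}$, where $\alpha'$ is fixed and $\det\alpha'=\det A=\det\alpha\det\beta$. Apply congruence by $P$ and then a shift. The new upper right coefficients are $E'_k=R_{k+1}w$. The other blocks of the coefficient of $t^k$ depend only on $R_0,\dots,R_k$, hence only on $E'_0,\dots,E'_{k-1}$. In total the parity has changed by $Nm+l$, and $N$ is odd.
\end{proof}

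\section{Proof of Theorems~\ref{thm:diff} and~\ref{thm:main}(a)}\label{sec:proof}

We first cover the elements that are close to the identity.

\begin{prop}\label{prop:small}
Let $g,x\in G$ and $s=\rk(x-1)$. Assume that $s\ge2$, that $s\ge3$ if $G$ is symplectic and $q$ is odd, and that
\[n\ge4000\,(s+e(g)).\]
Then for every $\delta\in\tG/G$ there is $h\in\delta$ such that $h^{-1}ghg^{-1}$ is conjugate to $x$ in $G$.
\end{prop}

\begin{proof}
Let $A$ be the matrix of a reduced presentation of $x$. By Lemma~\ref{lem:wall}(b), it suffices to find a reduced $\delta$-trivial presentation whose matrix is congruent to $A$. Since $x\in G$, Lemma~\ref{lem:wall}(d) gives $\overline{\det A}=(-1)^s\det A$ in the linear and unitary cases. In the orthogonal case it shows that $s$ is even and $\det A\equiv1$. The hypothesis on $n$ lets us use Lemma~\ref{lem:seed} for all $m\le s$ and $L\le300$.

In Steps 1--3 we exclude the case where $s=2$ and $A$ is alternating.

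\medskip\noindent\emph{Step 1: the right size and determinant.}
We find a $27$-flexible triple $(\alpha,\beta,\delta_0)$ of size $(p,m)$ such that
\[p+m=s,\qquad m\le p\le6m,\qquad\det\alpha\det\beta\equiv\det A,\]
and such that $m$ is even if $A$ is alternating.

Suppose that $s\notin\{2,4\}$. Let $m$ be the largest integer with $m\le s/3$ and $s-m$ even. Then $m\ge1$ and $s\le3m+4\le7m$. Take an $85$-flexible seed of size $(m_0,m_0)$, where $m_0=(s-m)/2\ge m$. Apply Lemma~\ref{lem:extend} with a presentation $(0,\kappa)$ of size $m$. We need $\tau^{m_0}\det\kappa\equiv\det A$, and we choose $\kappa$ as follows.
\begin{itemize}
\item In the symplectic case, $\kappa$ is diagonal with the required determinant.
\item In the orthogonal case, $m$ is even and $\kappa$ is alternating.
\item In the linear and unitary cases, $\kappa=\theta I$, where $\theta$ is a unit with $\bar\theta=-\theta$. Then $\theta^{-m}\det A$ lies in $\F_q^\times$, so it is a norm.
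\end{itemize}

Suppose that $s\in\{2,4\}$ and $\det A\equiv\tau^{s/2}$. Then a seed with $m=s/2$ will do.

In the only remaining case, $G$ is symplectic, $q$ is odd, $s=4$, and $\det A$ is not a square. In particular $A$ is not alternating. Take a $259$-flexible seed of size $(1,1)$. Apply Lemma~\ref{lem:extend} twice, with $\kappa=(1)$ and then $\kappa=(-\det A)$. The result is $27$-flexible of size $(3,1)$.

In the orthogonal case we choose the parity of the seed so that $\delta_0$ and $\delta$ have the same parity.

\medskip\noindent\emph{Step 2: the right matrix.}
By Lemma~\ref{lem:wall}(c), we may assume that $A=\smat{\alpha_1}{E_0}{0}{\beta_1}$ with blocks of sizes $p$ and $m$. We have
\[\det\alpha_1/\det\beta_1^*\equiv\det A\equiv\det\alpha/\det\beta^*.\]
Rescaling the first basis vector multiplies $\det\alpha_1$ by an arbitrary norm, so we may assume that the two outer terms are equal. By Lemma~\ref{lem:steer}, $(\alpha_1,\beta_1,\delta)$ is $15$-flexible. Every choice of $E_1,\dots,E_{15}$ now gives a $\delta$-trivial presentation $(v,A)$.

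\medskip\noindent\emph{Step 3: a reduced presentation.}
Choose $E_1,\dots,E_{15}$ independently and uniformly. Fix a non-zero $\xi=\binom{\xi_1}{\xi_2}\in F^{p+m}$. If $v\xi=0$, then $R_k\xi=0$ and $\xi^*R_k=0$ for all $k\ge1$. Condition on $E_1,\dots,E_{k-1}$, which fixes the starred blocks of $R_k$. If $\xi_2\ne0$, the first equation prescribes $E_k\xi_2$. If $\xi_1\ne0$, the second prescribes $\xi_1^*E_k$. In both cases this has probability at most $q^{-m}$. So $v$ is dependent with probability at most $|F|^sq^{-15m}\le q^{-m}<1$.

\medskip\noindent\emph{Step 4: root elements.}
Let $s=2$ and let $A$ be alternating. All such matrices are congruent, and $G$ is orthogonal, or symplectic with $q$ even.

Suppose that $G$ is orthogonal. For a singular vector $w$ and $a\in w^\perp$, let
\[T(w,a)=\Big[(a,w),\mat{Q(a)}{1}{-1}{0}\Big]\in G\]
be the Eichler transformation. It satisfies $T(w,a)T(w,a')=T(w,a+a')$, and $T(a,w)=T(w,a)^{-1}$ if $a$ is singular too.

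By Lemmas~\ref{lem:seed} and~\ref{lem:steer}, the triple $(1,1,\delta)$ of size $(1,1)$ is $5$-flexible. Take $E_0=2$, let $(v_1,v_2)$ be the vectors of the presentation, and put $w=v_2-v_1$. Then $w$ is singular, $v_1\perp w$, and the presented element is $T(w,v_1)$. The number $\mu_k=b(w,g^kw)$ equals $-E_k$ plus a function of the earlier $E_i$. So $\mu_1,\dots,\mu_5$ can be chosen successively, and they determine $R_k$ as soon as $\mu_k$ is chosen.

Take $\mu_1=0$, and put $u=T(g^{-1}w,w)\in G$ and $a=g^{-1}w+v_1+gw$. Then
\[u^{-1}\,T(w,v_1)g\,u=T(w,g^{-1}w)\,T(w,v_1)\,T(w,gw)\,g=T(w,a)\,g.\]
So the defining presentation of $T(w,a)$ is $\delta$-trivial. Now
\[Q(a)=1+b(w,gv_1)+b(v_1,gw)+\mu_2,\qquad b(w,g^4a)=\mu_3+b(w,g^4v_1)+\mu_5.\]
Choose $\mu_2$ so that $Q(a)=0$, which makes the matrix alternating. Take $\mu_3=1$ and $\mu_4=0$, and choose $\mu_5$ so that $b(w,g^4a)=1$. The functionals $b(w,g^3\,\cdot)$ and $b(w,g^4\,\cdot)$ then show that $w$ and $a$ are independent.

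Finally, suppose that $G$ is symplectic and $q$ is even. There is only one coset. By Lemma~\ref{lem:moments}, there is $y$ such that $y,gy,g^2y$ are independent and pairwise orthogonal. Put $J=\smat0110$ and $u=[(y,gy),J]$. Then $u^{-1}gug^{-1}=[(gy,\ y+g^2y),J]$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
We may assume that $\eta\le1/8000$. Choose $\epsilon$ small and $n_0$ large, so that Corollary~\ref{cor:large} applies and Lemma~\ref{lem:eigen} gives $e(g)\le\eta n$ for $g\in C$. Let $x\ne1$ satisfy none of (i)--(iii).

If $\rk(x-1)\ge\eta n$, then $\supp(x)\ge\eta n$, and $x\in C'C^{-1}$ by Corollary~\ref{cor:large}. Otherwise, write $C'=\{h^{-1}gh:h\in\delta\}$ for a coset $\delta$. By Proposition~\ref{prop:small}, $C'C^{-1}$ contains a $G$-conjugate of $x$, and hence $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $G=\Omega^\pm_n(q)$ contain $-1$. Lift the given class of $S$ to a class $C$ of $G$, which is at least as large. Lift the target to $x\in G\setminus\{\pm1\}$. If $q$ is odd, we choose between the lifts $x$ and $-x$ so that $\dim\ker(x+1)\le n/2$. An eigenvalue $\lambda\ne\pm1$ has the same multiplicity as $\lambda^{-1}$. Hence $\rk(x-\lambda)\ge n/2$ for all $\lambda\ne1$. Also $\rk(x-1)$ is even.

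By Theorem~\ref{thm:real}, $C$ is a $\tG$-conjugate of $C^{-1}$. Apply Theorem~\ref{thm:diff} with $\eta=1/2$ to the class $C^{-1}$ and its conjugate $C$. This gives $x\in C^2$, after halving $\epsilon$ to account for the centre.
\end{proof}

\section{Counterexamples}\label{sec:examples}

We use two observations. The first underlies the examples in~\cite{She}. If $\lambda/\mu$ is not an eigenvalue of $g_2$, then $g_1-\lambda g_2^{-1}$ is injective on $\ker(g_1-\mu)$, so
\begin{equation}\label{eq:rank}
\rk(g_1g_2-\lambda)\ge\dim\ker(g_1-\mu).
\end{equation}
The second is that for $x=[v,A]$ we have $1-txg=(1-tg)+t\,vA^{-1}v^*g$, and hence
\begin{equation}\label{eq:det}
\det(1-txg)/\det(1-tg)=\det R(t)/\det A.
\end{equation}
In particular, if $x$ is a transvection and $xg$ has the same characteristic polynomial as $g$, then $b(v,g^kv)=0$ for all $k$.

The centralizer of $g$ has order at most $q^{2ne(g)}$. So elements with bounded $e(g)$ have classes of size $|S|^{1-O(1/n)}$.

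\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
In each case we give $g\in G$ with $e(g)\le4$, and a non-central $x\in G$, such that $g_1g_2\ne zx$ for all $g_1,g_2\in g^G$ and all central $z\in G$.

\emph{Linear and unitary groups.} Put $q'=q$ or $q'=-q$, respectively. By Zsigmondy's theorem there is a prime $r$ modulo which $q'$ has order $5$. Let $h$ be an element of order $r$ in $SL_5(q)$ or $SU_5(q)$. Its eigenvalues are $\mu^{q'^i}$, for some $\mu$ of order $r$. Let $g=h\oplus h\oplus u$ with $u$ regular unipotent, and let $x$ be a transvection. The order of $z$ is prime to $r$, and $-1$ is not a power of $q'$ modulo $r$. So $z/\mu$ is not an eigenvalue of $g$, and $\rk(g_1g_2-z)\ge2$ by~\eqref{eq:rank}.

\emph{Symplectic groups.} Let $g=I_2\oplus g'$, with $g'\in Sp_{n-2}(q)$ irreducible, and let $x=[v,A]$ be a transvection. If $z=-1\ne1$, apply~\eqref{eq:rank} with $\mu=1$. If $g_1g_2=x$, then $xg_2^{-1}=g_1$ has the same characteristic polynomial as $g_2^{-1}$. By~\eqref{eq:det}, the $g_2$-submodule generated by $v$ is totally isotropic. It therefore lies in the fixed plane of $g_2$. Then $x$ commutes with $g_2$, so $g_1$ is not semisimple, a contradiction.

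\emph{Orthogonal groups with $-1\notin G$.} Here $q$ is odd and $S=G$. Let $g$ be the sum of a single unipotent Jordan block of odd size and an identity block of size $2$ or $3$. Let $x\in G$ be $-1$ times a product of at most two reflections. Then $\rk(x+1)\le2$, while $\rk(g_1g_2+1)\ge3$ by~\eqref{eq:rank}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:family}]
Suppose that the dimensions are bounded. For small $\epsilon_1$, classes of size above $|S|^{1-\epsilon_1}$ do not occur in a given finite list of groups. Nor do they occur in groups of Lie type of bounded rank, where every centralizer has order at least a fixed power of $|S|$ \cite[Section~6]{FG}. In the other members of the family, such classes satisfy $S\setminus\{1\}\subseteq C^2$ by Theorem~\ref{thm:main}(a) and the main theorem of~\cite{KLMS}. Smaller classes are covered by~\cite{GPSS}.

Conversely, for large $n$ the classes in Theorem~\ref{thm:main}(b) satisfy $|C|^{1+\epsilon}>|S|$. Their squares miss a whole non-trivial class, so $|C^2|<|S|-1$.
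\end{proof}

\subsection*{The exceptions in Theorem~\ref{thm:diff} occur}
We take $C'=C=g^G$.

(i) The groups $SL_n(q)$, $Sp_n(q)$, and $SU_n(q)$ with $n$ odd contain irreducible elements $g$. For these, the remark after~\eqref{eq:det} shows that $CC^{-1}$ contains no transvection. For $SL_n(q)$ this is an observation of Uhlig; see~\cite{She}.

(ii) Let $q$ be odd and let $g\in Sp_n(q)$ be regular unipotent. Put $N=g-1$. For $i<n/2$, the form $b(y,N^{n-2i-1}y')$ on $N^iV$ equals $(-1)^ic\,\phi(y)\phi(y')$ for a non-zero functional $\phi$. Modulo squares, $c$ depends only on the class of $g$. Let $x=[v,A]$ with $A=\smat{1}{1}{0}{\nu}$, where $-\nu$ is not a square. As $v^*v\ne0$, the largest $i$ with $v_1,v_2\in N^iV$ satisfies $i<n/2$. So the rational function $R(t)$ has a pole of order $n-2i$ at $t=1$, with leading coefficient $(-1)^ic\,\xi\xi^*$ for a non-zero $\xi\in F^2$.

Suppose that $g'=xg$ is conjugate to $g$. Then $\det R=\nu$ by~\eqref{eq:det}. The identities $v^*g'=A^*A^{-1}v^*g$ and $(1-tg')^{-1}v=(1-tg)^{-1}vR^{-1}A$ show that the series of $(v,-A^*)$ with respect to $g'$ is
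\[-A^*R^{-1}A=-\nu^{-1}A^*\operatorname{adj}(R)A.\]
It has a pole of the same order at $t=1$. Comparing leading coefficients gives $c\equiv-c/\nu$, a contradiction. So $x\notin CC^{-1}$.

(iii) If $g$ is unipotent with $k$ Jordan blocks, then~\eqref{eq:rank} gives $\rk(x-\lambda)\ge k$ for all $x\in CC^{-1}$ and all $\lambda\ne1$. The hypothesis $|C|\ge|G|^{1-\epsilon}$ allows $k$ to be a fixed multiple of $\epsilon n$.

\begin{thebibliography}{99}
\bibitem{BIP} D.~Burago, S.~Ivanov and L.~Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008).
\bibitem{FG} J.~Fulman and R.~Guralnick, \emph{Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements}, Trans. Amer. Math. Soc. 364 (2012).
\bibitem{GPSS} N.~Gill, L.~Pyber, I.~Short and E.~Szab\'o, \emph{On the product decomposition conjecture for finite simple groups}, Groups Geom. Dyn. 7 (2013).
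\bibitem{Gow} R.~Gow, \emph{Products of two involutions in classical groups of characteristic 2}, J. Algebra 71 (1981).
\bibitem{GLT} R.~Guralnick, M.~Larsen and P.~H.~Tiep, \emph{Character levels and character bounds for finite classical groups}, Invent. Math. 235 (2024); arXiv:1904.08070.
\bibitem{KLMS} N.~Keller, N.~Lifshitz, A.~Marmor and O.~Sheinfeld, \emph{The robust Thompson's conjecture for alternating groups}, arXiv:2609.31453.
\bibitem{LT1} M.~Larsen and P.~H.~Tiep, \emph{Uniform character bounds for finite classical groups}, Ann. of Math. 200 (2024); arXiv:2403.09046.
\bibitem{LT2} M.~Larsen and P.~H.~Tiep, \emph{Character estimates for finite classical groups and the asymptotic Thompson conjecture}, arXiv:2403.09047.
\bibitem{LWZ} J.~Liao, L.~Wang and J.~Zhang, \emph{Thompson's conjecture for finite simple groups of Lie type over small fields}, arXiv:2608.17891.
\bibitem{LS} M.~W.~Liebeck and A.~Shalev, \emph{Character degrees and random walks in finite groups of Lie type}, Proc. London Math. Soc. 90 (2005).
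\bibitem{Sha} A.~Shalev, \emph{Word maps, conjugacy classes, and a noncommutative Waring-type theorem}, Ann. of Math. 170 (2009).
\bibitem{She} O.~Sheinfeld, \emph{On Shalev's quantitative version of Thompson's conjecture}, arXiv:2609.22004.
\bibitem{Tho} R.~C.~Thompson, \emph{Commutators in the special and general linear groups}, Trans. Amer. Math. Soc. 101 (1961); \emph{On matrix commutators}, Portugal. Math. 21 (1962); \emph{Commutators of matrices with coefficients from the field of two elements}, Duke Math. J. 29 (1962).
\bibitem{Vas} L.~N.~Vaserstein, \emph{On the stabilization of the general linear group over a ring}, Mat. Sb. 79 (1969).
\bibitem{Wal} G.~E.~Wall, \emph{On the conjugacy classes in the unitary, symplectic and orthogonal groups}, J. Austral. Math. Soc. 3 (1963).
\bibitem{Won} M.~J.~Wonenburger, \emph{Transformations which are products of two involutions}, J. Math. Mech. 16 (1966).
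\end{thebibliography}

\end{document}
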